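\documentclass[11pt]{article}
\usepackage{palatino,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{\mathsf{Var}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\w}{\mathsf{wt}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\In}{\mathsf{in}}
\newcommand{\Out}{\mathsf{out}}
\newcommand{\calT}{\mathcal{T}}

\begin{document}

\title{\bf Hardness of Directed Multicut\\ with a Growing Number of Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Directed Multicut with $k$ source-sink pairs has a trivial $k$-approximation, which is known to be optimal when $k$ is a constant. We let $k$ grow with the number $n$ of vertices and prove the following. The hardness results assume only that NP has no quasi-polynomial time algorithms, and they hold in unweighted acyclic graphs.
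\begin{itemize}
\item For every $\epsilon>0$ there is $c>0$ such that the problem is hard to approximate within $k^{1-\epsilon}$ for all $k\le 2^{c\sqrt{\log n/\log\log n}}$.
\item There is $c>0$ such that the problem is hard to approximate within $k-(\log n)^{-c}$ for all $k\le(\log n)^c$.
\item The range in the second result is optimal up to the exponent $c$: there is a polynomial time $(k-1)$-approximation once $k\ge C\log^9 n$.
\end{itemize}
The first result comes from a dictatorship test of size $k^{O(\log\log k)}$ that can be composed with itself. Each composition multiplies the gap and keeps the same $k$ pairs.
\end{abstract}

\section{Introduction}

Tight hardness results for cut problems are usually proved by turning an integrality gap instance into a dictatorship test and combining the test with Unique Games. For Directed Multicut, Lee~\cite{Lee17} and, independently, Chekuri and Madan~\cite{CM17} showed in this way that cutting each pair separately is the best possible algorithm for any fixed number of pairs. The recent proof of the Unique Games Conjecture~\cite{OAI-UG} makes their results unconditional.

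This method treats the number $k$ of pairs as a constant. It starts from the gap instance of Saks, Samorodnitsky and Zosin~\cite{SSZ04}, whose size is exponential in $k$. Thus, even with an ideal source of hardness, it stops at $k=O(\log n)$.

We show that the trivial algorithm stays nearly optimal for superpolylogarithmic $k$. We also determine, up to a polynomial, the largest $k$ for which it is optimal up to an additive $o(1)$. Our reductions start from Label Cover and do not use Unique Games.

\subsection{Problem and Results}

In \emph{Directed Multicut}, the input is an arc-weighted directed graph on $n$ vertices with pairs $(s_1,t_1),\dots,(s_k,t_k)$. We seek a minimum-weight set of arcs whose removal \emph{separates} every pair, that is, leaves no path from $s_j$ to $t_j$. Besides the ratio $k$, there is the ratio $\tilde O(n^{11/23})$ of Agarwal, Alon and Charikar~\cite{AAC07}, recently improved by Bodwin and Samborska~\cite{BS26}. The hardness factor is $k-\epsilon$ for constant $k$~\cite{Lee17,CM17}. For large $k$, Chuzhoy and Khanna~\cite{CK09} proved a factor $2^{\Omega(\log^{1-\epsilon}n)}$, which is $k^{o(1)}$ on their instances.

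\paragraph{Hardness.}
Let $k=k(n)\ge2$ be computable in time polynomial in $n$. We call a ratio \emph{quasi-NP-hard} if achieving it in polynomial time on $n$-vertex instances with $k(n)$ pairs would imply $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log N)^{O(1)}})$. Our main result gives the optimal exponent of $k$.

\begin{thm}\label{thm:many}
For every $\epsilon>0$ there is $c>0$ such that for every $k\le2^{c\sqrt{\log n/\log\log n}}$, Directed Multicut with $k$ pairs is quasi-NP-hard to approximate within a factor $k^{1-\epsilon}$, even in unweighted acyclic graphs.
\end{thm}

For polylogarithmic $k$, we keep the full factor of \cite[Theorem 1.1]{Lee17}, with a vanishing error.

\begin{thm}\label{thm:few}
There is $c>0$ such that for every $k\le(\log n)^c$, Directed Multicut with $k$ pairs is quasi-NP-hard to approximate within a factor $k-(\log n)^{-c}$, even in unweighted acyclic graphs.
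\end{thm}

For constant $k$ and constant error, the same reduction runs in polynomial time and recovers NP-hardness of the factor $k-\epsilon$.

\paragraph{Approximation.}
One might hope that the factor $k-\epsilon$ is hard throughout the range of Theorem~\ref{thm:many}. It is not.

\begin{thm}\label{thm:alg}
Directed Multicut has a polynomial time algorithm with approximation ratio $k-\Omega(k/\log^2n)+O(\log^7n)$. In particular, the ratio is at most $k-1$ when $k\ge C\log^9n$, for an absolute constant $C$.
\end{thm}

We do not know whether Theorem~\ref{thm:many} extends to $k=n^{\Omega(1)}$, or whether it holds assuming only $\mathrm P\ne\mathrm{NP}$.

\subsection{Techniques}

The vertices of our dictatorship tests are matrices with one column for each pair. A dictator reads a single row and gives a cheap multicut. We prove soundness of a test only against cuts that are invariant under permuting the rows, in the spirit of the symmetry gap~\cite{EVW13}.

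To enforce this invariance we build a metric space that we call a \emph{selector}. If a given formula is satisfiable, a Lipschitz map on this space selects a row. Otherwise, every Lipschitz function is almost symmetric. The selector adapts OpenAI's proof of factor-two hardness for Vertex Cover~\cite{OAI-VC}. From that proof we take the positions that pairwise share Label Cover constraints, the study of the variance of a Lipschitz function of a random sum, and the decoding of labels from averaged gradients. We shorten the tables by using nearly orthogonal vectors, and we restrict what a position knows by allowing other positions to be absent. Theorem~\ref{thm:few} follows by combining the selector with a symmetric version of Lee's test.

For Theorem~\ref{thm:many}, we repeatedly replace each cuttable \emph{cell} of a test by a whole instance with the same $k$ pairs. The difficulty is that a multicut of the inner instance \emph{leaks}: $s_j$ may still reach $t_{j'}$ for $j'\ne j$. The dictators of the outer test must tolerate this. We construct such a test in a Gaussian space of dimension $O(\log k)$. Crossing a cell on behalf of pair $j$ lowers column $j$ in a few rows and raises the other columns in those rows. For a large constant $Q$, a dictator costs $O(\log Q)$, while symmetric cuts for different pairs contain sets of weight at least $2$ that overlap in weight at most $1/Q$. Both the cost and the overlap multiply under composition, so about $\log_Qk$ rounds suffice.

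\section{Preliminaries}\label{sec:prelim}

\paragraph{Graph Terminology.}
Weights are positive rationals or $\infty$, and $\OPT(G)$ is the minimum weight of a multicut. We first construct weighted graphs with cycles. Two transformations remove these features, with a blow-up polynomial in the size and in the inverse of the allowed error.

To remove cycles, take vertices $(v,i)$ for $0\le i\le T$ and pairs $((s_j,0),(t_j,T))$. Add arcs $(v,i-1)\to(v,i)$ of weight $\infty$, and arcs $(u,i-1)\to(v,i)$ of weight $\w(u,v)/T$ for every arc $(u,v)$. A multicut of $G$ lifts to one of the same weight. Conversely, a multicut of the new graph consists of $T$ arc sets of $G$, one for each step. Whenever one of them fails to separate pair $j$, the set of vertices reached from $s_j$ grows at that step. So all but $k|V(G)|$ of them are multicuts, and the optimum is at least $(1-k|V(G)|/T)\OPT(G)$.

To remove weights, round them up to multiples of $1/T'$ for a large $T'$, and replace $\infty$ by an integer exceeding the soundness threshold. Then replace an arc of weight $i/T'$ by $i$ parallel paths of length two.

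\paragraph{Dictatorship Tests.}
Vectors and matrices are compared entrywise. Adding a scalar to $z\in\RR^{R\times k}$ adds it to every entry, and adding a vector in $\RR^k$ adds it to every row. The group $S_R$ acts by permuting rows.

\begin{defi}
A \emph{test} $\calT$ with $R$ rows is a finite set of weighted \emph{cells}. Each cell $c$ has \emph{ports} $\In_j(c),\Out_j(c)\in\mathbb Q^{R\times k}$ for $j\in[k]$. Row $r$ is \emph{quiet} in $c$ if all $2k$ ports of $c$ have the same $r$th row. Let
\[
\cost(\calT):=\max_{r\in[R]}\ \w(\{c: r\text{ is not quiet in }c\}).
\]
The test is \emph{leak-proof} if $\In_j(c)\le\Out_{j'}(c)$ for all $c$ and all $j\ne j'$.
\end{defi}

\begin{defi}
A \emph{$j$-separator} is an upward closed set $U\subseteq\RR^{R\times k}$ that contains every matrix whose $j$th column is entirely positive, and no matrix whose $j$th column is entirely nonpositive. It is \emph{symmetric} if it is invariant under $S_R$. It \emph{cuts} $c$ if $\In_j(c)\in U$ and $\Out_j(c)\notin U$.
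\end{defi}

The dictator $r$ corresponds to the separators $\{z:z_{rj}>0\}$, $j\in[k]$. Together they cut cells of weight at most $\cost(\calT)$.

\paragraph{Analytic Tools.}
We write $|\cdot|$ for the Euclidean norm and $\Phi$ for the standard Gaussian distribution function. For any $K\ge2$ and $\rho\in(0,1)$, there are $K$ vectors in $\{\pm1/\sqrt d\}^d$ with pairwise inner products in $[-\rho,\rho]$, where $d=O(\rho^{-2}\log K)$ is a perfect square. By Hoeffding's inequality, a greedy search finds them in time $2^{O(d)}$. We use the Poincar\'e inequality $\Var g\le\E|\nabla g|^2$ for the uniform measure on $[-1,1]^d$.

The next lemma is an instance of Talagrand's $L^1$--$L^2$ method; see~\cite{CL12}.

\begin{lem}\label{lem:conc}
Let $Y_1,\dots,Y_m$ be independent standard Gaussian vectors of the same dimension, and suppose $|g(Y)-g(Y')|\le\max_r|Y_r-Y'_r|$ for all $Y,Y'$. Suppose $[m]$ is partitioned into classes of size at least $q\ge2$, and $g$ is invariant under permutations within each class. Then $\Var g\le2/\ln q$.
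\end{lem}
\begin{proof}
Almost everywhere, $\sum_r|\nabla_rg|\le1$. So the numbers $a_r:=\E|\nabla_rg|$ have sum at most $1$, and by symmetry $a_r\le1/q$. Let $T_\rho$ be the Gaussian noise operator. The Hermite expansion and the hypercontractive inequality $\|T_\rho h\|_2\le\|h\|_{1+\rho^2}$ give
\[
\Var g=\int_0^1\sum_r\|T_{\sqrt v}\nabla_rg\|_2^2\,dv
\le\int_0^1\sum_ra_r^{2/(1+v)}\,dv
\le\int_0^1q^{-(1-v)/2}\,dv\le\frac2{\ln q}.\qedhere
\]
\end{proof}

\paragraph{Organization.}
Sections~\ref{sec:few} and~\ref{sec:many} present the two tests. Section~\ref{sec:red} combines them with Label Cover to prove Theorems~\ref{thm:many} and~\ref{thm:few}. Section~\ref{sec:alg} proves Theorem~\ref{thm:alg}.

\section{Directed Multicut with Few Pairs}\label{sec:few}

The following test $\calT^{\sf grid}_{k,R}$ is Lee's length-control test~\cite{Lee17} in our notation. Its cells are the pairs $(\alpha,\ell)$, where $\alpha\in[R]^k$ and $\ell$ is a permutation of $[R]$. Each cell has weight $R^{1-k}/R!$, so the total weight is $R$. The ports do not depend on $j$:
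\[
\In(\alpha,\ell)_{ri}=\ell(r)-\alpha_i+1,\qquad
\Out(\alpha,\ell)_{ri}=(\ell(r)\bmod R)-\alpha_i+1.
\]

\paragraph{Completeness.}
Row $r$ is quiet unless $\ell(r)=R$. Hence the cost is $1$.

\paragraph{Soundness.}
We use the gap instance of Saks et al.

\begin{thm}[\cite{SSZ04}]\label{thm:ssz}
Join two points of $[R]^k$ if their $\ell_\infty$ distance is $1$. If $A\subseteq[R]^k$ meets every path from $\{\alpha_j=1\}$ to $\{\alpha_j=R\}$ for every $j$, then $|A|\ge k(R-1)^{k-1}$.
\end{thm}

\begin{lem}\label{lem:grid}
Let $U_j$ be a symmetric $j$-separator for each $j\in[k]$. The cells cut by at least one $U_j$ have total weight at least $k-k^2/R$.
\end{lem}
\begin{proof}
By symmetry, whether a port of $(\alpha,\ell)$ lies in $U_j$ does not depend on $\ell$, so we omit $\ell$. If $\alpha_j=1$ then $\In(\alpha)\in U_j$, and if $\alpha_j=R$ then $\Out(\alpha)\notin U_j$. If $\alpha$ and $\beta$ are adjacent, then $\Out(\alpha)\le\In(\beta)$ after permuting rows. So every path from $\{\alpha_j=1\}$ to $\{\alpha_j=R\}$ contains a point that $U_j$ cuts. By Theorem~\ref{thm:ssz}, the weight cut is at least $k(1-1/R)^{k-1}\ge k-k^2/R$.
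\end{proof}

\section{Directed Multicut with Many Pairs}\label{sec:many}

We now construct a leak-proof test $\calT^{\sf gauss}_{k,Q}$, for $k\ge16$ and a sufficiently large integer $Q$. Put
\[
B=\lceil5\sqrt{\ln Q}\rceil,\qquad\gamma=\frac1{QB},\qquad\zeta=c_0\gamma,\qquad W=\frac{C_0B}\zeta,
\]
where $c_0$ is a small and $C_0$ is a large absolute constant, fixed in that order by the analysis. Let $m$ be a sufficiently large multiple of $Q^3$. In this section, $O,\Omega,\Theta$ hide absolute constants. The notation $o(1)$ refers to $m\to\infty$ with $Q$ fixed, uniformly in $k$ and in the separator. Thus $m$ will depend only on $Q$.

Fix unit vectors $v_1,\dots,v_k\in\{\pm1/\sqrt d\}^d$ with $d=O(\log k)$ and $|\langle v_i,v_j\rangle|\le\frac13$ for $i\neq j$. Define the linear map $\lambda:\RR\times\RR^d\to\RR^k$ by $\lambda_i(y_0,y')=y_0+\langle v_i,y'\rangle$. Note that $|\lambda_i(y)|\le\sqrt2|y|$. For $a\ge0$, the vector $w_j(a):=(-a,(a+1)v_j)$ satisfies
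\begin{equation}\label{eq:w}
\lambda_j(w_j(a))=1,\qquad-\tfrac{4a+1}3\le\lambda_i(w_j(a))\le-\tfrac{2a-1}3\quad(i\ne j).
\end{equation}
Write $w_j:=w_j(2)$, so that $\lambda_i(w_j)\in[-3,-1]$ for $i\ne j$. For $x\in\RR^k$, let $[x]_B$ be $x$ with each entry clipped to $[-B,B]$.

Given $Y=(Y_1,\dots,Y_m)\in(\RR^{d+1})^m$, define matrices $T_j^+(Y)$ and $T_j^-(Y)$ with the following rows.
\begin{itemize}
\item For $1\le r\le m/Q$, there is a \emph{jump row} $[\lambda(Y_r\pm w_j/B)]_B$.
\item For $m/Q<r\le m$, there is a \emph{plain row} $[\lambda(Y_r)]_B$.
\item For each multiple $h$ of $\gamma$ in $[-B-1,B+1]$, there are $m/Q^3$ rows equal to $h\pm\gamma\lambda(w_j)$. They form \emph{rung $h$} of the \emph{ladder}.
\end{itemize}
There are at most $5QB^2$ rungs, and hence at most $m/Q$ ladder rows. Let $R$ be the total number of rows.

Let $Y_1,\dots,Y_m\sim N(0,I)$ and $y\sim N(0,B^2I)$ be independent vectors in $\RR^{d+1}$. By Chebyshev's inequality, a centered cube of side $O(B\sqrt{mdW})$ contains $(y,Y)$ with probability at least $1-1/W$. Divide this cube into boxes of side $\zeta/(20d)$. For each box, with center $(y,Y)$, and each $\sigma\in S_R$, create a cell with ports
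\[
\In_j=\sigma T_j^+(Y)+\lambda(y),\qquad\Out_j=\sigma T_j^-(Y)+\lambda(y).
\]
Its weight is a rational number between $W\Pr[\text{box}]/R!$ and twice that, independent of $\sigma$. Moving $(y,Y)$ within a box changes each entry of these matrices by at most $\zeta/5$.

\paragraph{Completeness.}
For $j\ne j'$, \eqref{eq:w} gives $\lambda(w_j)\le-\lambda(w_{j'})$. Clipping is monotone, so the test is leak-proof. Plain rows are quiet, and a random $\sigma$ puts a plain row in any given place with probability at least $1-2/Q$. Therefore the cost is at most $4W/Q=O(\log Q)$.

\paragraph{Soundness.}
A cell changes only a few rows. Nevertheless, up to a permutation, the distribution of the matrix behaves as if every row moved a little in the direction of pair $j$. The ladder takes care of the Gaussian tails.

\begin{lem}\label{lem:match}
There is an absolute constant $a\ge16$ for which the following holds with $u_j:=\zeta w_j(a)$. For every $j$, there is a coupling $(Y,Y')$ of two copies of $Y$ such that with probability $1-o(1)$, some $\sigma\in S_R$ satisfies
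\[
T_j^+(Y)-\sigma T_j^-(Y')\ge\lambda(u_j)+\zeta\qquad\text{in every row.}
\]
\end{lem}
\begin{proof}
It suffices to match the rows so that each difference is $\Omega(\gamma)$ in column $j$ and at least $-O(\gamma)$ in the other columns. By \eqref{eq:w}, we can then choose $c_0$ small and $a$ large.

Call $Y_r+w_j/B$ (for a jump row) or $Y_r$ (for a plain row) the \emph{point} of row $r$ of $T_j^+(Y)$. Define the points of $T_j^-(Y')$ in the same way, with $-w_j/B$. First sample the components of all $Y_r$ and $Y'_r$ along $w_j$ independently. Sort each of the two lists of $m$ points by the coordinate along $w_j$, and pair rows of equal rank. Then give the two rows of each pair the same fresh Gaussian component orthogonal to $w_j$. Both $Y$ and $Y'$ have the correct distribution.

Let $\kappa=|w_j|/B=\sqrt{13}/B$. By the Glivenko--Cantelli theorem, the empirical distribution functions of the two lists of coordinates converge uniformly to
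\[
\Phi_\pm(x)=(1-\tfrac1Q)\Phi(x)+\tfrac1Q\Phi(x\mp\kappa).
\]
For $|x|\le B$, the Gaussian density is $\Theta(\Phi'(x))$ throughout $[x-2\kappa,x+2\kappa]$. Hence $\Phi(x)-\Phi_+(x)=\Theta(\gamma\Phi'(x))$, and $\Phi_+'=\Theta(\Phi'(x))$ on $[x,x+\kappa]$. This interval contains $\Phi_+^{-1}(\Phi(x))$, which therefore equals $x+\Theta(\gamma)$. In the same way, $\Phi_-^{-1}(\Phi(x))=x-\Theta(\gamma)$.

So with probability $1-o(1)$, in every pair whose rank lies in $[\Phi(-B)m,\Phi(B)m]$, the two points differ by $tw_j$ with $t=\Theta(\gamma)$. If neither $j$th entry is clipped, the two rows differ by $t$ in column $j$ and by at least $-3t$ elsewhere. Call all other pairs \emph{bad}. Since $\lambda_j(Y_r)\sim N(0,2)$, with probability $1-o(1)$ the fraction of bad pairs is at most
\[
2\Phi(-B)+4\Phi\bigl(-(B-1)/\sqrt2\bigr)+o(1)<Q^{-3}.
\]
Declare further pairs bad until there are exactly $m/Q^3$, and break up the bad pairs.

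Match rung $h-\gamma$ of $T_j^+$ with rung $h$ of $T_j^-$. The difference is $-\gamma+2\gamma\lambda(w_j)$, which is $\gamma$ in column $j$ and at least $-7\gamma$ elsewhere. Finally, match the top rung of $T_j^+$ with the bad rows of $T_j^-$, and the bad rows of $T_j^+$ with the bottom rung of $T_j^-$. These differences are at least $1-3\gamma$ in every column.
\end{proof}

\begin{lem}\label{lem:gauss}
To every symmetric $j$-separator $U$ one can assign a set $A_j(U)$ of cells cut by $U$, so that $\w(A_j(U))\ge2$ and
\[
\w\bigl(A_j(U)\cap A_{j'}(U')\bigr)\le1/Q
\]
whenever $j'\ne j$ and $U'$ is a symmetric $j'$-separator.
\end{lem}
\begin{proof}
Let $f(z):=\sup\{t\in\RR:z-t\in U\}$. This function is symmetric and monotone, and $f(z+t)=f(z)+t$. So it is $1$-Lipschitz in the maximum norm. It lies between the smallest and largest entries of column $j$. Moreover, $f(z)>0$ implies $z\in U$, and $f(z)<0$ implies $z\notin U$.

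Put $F^\pm(y):=\E_Yf(T_j^\pm(Y)+\lambda(y))$. These functions are continuous, and monotone in $\lambda(y)$. The integrands are always within $B+2$ of $\lambda_j(y)$, so Lemma~\ref{lem:match} gives
\begin{equation}\label{eq:drop}
F^-(y)\le F^+(y-u_j)-\zeta+o(1).
\end{equation}
Consider the points at which a walk with step $-u_j$ is about to cross the level $\zeta/2$ for the first time:
\[
O_j:=\bigl\{y:\ F^+(y+iu_j)>\zeta/2\text{ for all integers }i\ge0,\quad F^+(y-u_j)\le\zeta/2\bigr\}.
\]
Let $A_j(U)$ consist of the cells whose box contains a point $(y,Y)$ with
\begin{equation}\label{eq:wit}
y\in O_j,\qquad f(T_j^+(Y)+\lambda(y))>\zeta/4,\qquad f(T_j^-(Y)+\lambda(y))<-\zeta/4.
\end{equation}
By the choice of the box size, $U$ cuts all these cells.

\emph{Weight.} Each set $y+\mathbb Zu_j$ contains exactly one point of $O_j$, since $F^+(y+iu_j)\to\pm\infty$ as $i\to\pm\infty$. So every line parallel to $u_j$ meets $O_j$ in a set of length $|u_j|=\Theta(\zeta)$. Also, $|\lambda_j(y)|\le B+3$ on $O_j$. Write $y=y^\perp+su_j/|u_j|$ with $y^\perp$ orthogonal to $u_j$. With probability at least $\frac12$ we have $|\lambda_j(y^\perp)|\le2B$. In that case $y\in O_j$ forces $|s|=O(B)$, where the density of $s$ is $\Omega(1/B)$. Thus $\Pr[y\in O_j]=\Omega(\zeta/B)$, which is at least $6/W$ for large $C_0$.

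Fix $y\in O_j$. Then $F^+(y)>\zeta/2$, and $F^-(y)\le-\zeta/2+o(1)$ by \eqref{eq:drop}. Apply Lemma~\ref{lem:conc} to $Y\mapsto f(T_j^\pm(Y)+\lambda(y))/\sqrt2$, with the jump rows and the plain rows as the two classes. Both variances are $o(1)$, so \eqref{eq:wit} holds with probability at least $\frac12$ over $Y$. After discarding the outside of the cube, we get $\w(A_j(U))\ge W(3/W-1/W)=2$.

\emph{Overlap.} Let $\hat O_j$ be the set of $y$ with $\|\lambda(y-\bar y)\|_\infty<\zeta$ for some $\bar y\in O_j$. Define $\hat O_{j'}$ from $U'$ in the same way. The overlap has weight at most $2W\Pr[y\in\hat O_j\cap\hat O_{j'}]$.

Suppose that $y_1,y_2\in\hat O_j\cap\hat O_{j'}$ and $y_1-y_2=(t,s(v_j-v_{j'}))$. Exchanging $y_1$ with $y_2$, and then $j$ with $j'$, if necessary, we may assume $t,s\ge0$. We claim that $\rho:=t+2s/3<3\zeta$.

Otherwise, let $i=\lfloor\rho/\zeta\rfloor-2\ge1$. Then $\rho\le4i\zeta$, so $s\le6i\zeta$. Let $\bar y_1,\bar y_2\in O_j$ be the points witnessing $y_1,y_2\in\hat O_j$. The $j$th entry of $\lambda(\bar y_1-\bar y_2)$ is at least $\rho-2\zeta\ge i\zeta$. Every other entry is at least $-4s/3-2\zeta\ge-10i\zeta$. Since $a\ge16$, \eqref{eq:w} gives $\lambda(\bar y_1-\bar y_2)\ge\lambda(iu_j)$. Therefore
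\[
\zeta/2\ge F^+(\bar y_1-u_j)\ge F^+(\bar y_2+(i-1)u_j)>\zeta/2,
\]
a contradiction.

So $\hat O_j\cap\hat O_{j'}$ meets every translate of a fixed two-dimensional plane in a set of diameter $O(\zeta)$. Its probability is $O(\zeta^2/B^2)$. The overlap has weight $O(\zeta/B)=O(1/(QB^2))$, which is at most $1/Q$ for large $Q$.
\end{proof}

To summarize, $\calT^{\sf gauss}_{k,Q}$ is leak-proof, has cost $O(\log Q)$, and satisfies Lemma~\ref{lem:gauss}. Its number of rows and its total weight are bounded in terms of $Q$ alone. It can be constructed in time $d^{O_Q(d)}=k^{O_Q(\log\log k)}$.

\section{Hardness from Label Cover}\label{sec:red}

\subsection{Label Cover and Selectors}

A Label Cover instance is a bipartite multigraph with an alphabet for each side. Each edge, or \emph{constraint}, carries a map from the left alphabet to the right alphabet. A labeling satisfies the constraint if this map sends the label of its left endpoint to the label of its right endpoint. The value of the instance is the largest fraction of constraints that one labeling satisfies.

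\begin{thm}[\cite{AS98,ALMSS98,Raz98}]\label{thm:lc}
Given an integer $L\ge2$ and a 3SAT formula $\varphi$ of size $N$, one can construct in time $N^{O(\log L)}$ a Label Cover instance with alphabets of size $L^{O(1)}$. Its value is $1$ if $\varphi$ is satisfiable and at most $L^{-5}$ otherwise.
\end{thm}

The next lemma is the quantitative adaptation of~\cite{OAI-VC} described in the introduction. We call its output an \emph{$(R,\delta)$-selector} for $\varphi$.

\begin{lem}\label{lem:sel}
Given $\varphi$, $R\ge2$ and $\delta\in(0,1)$, one can construct in time $N^{(R/\delta)^{O(1)}}$ a finite probability space $(X,\mu)$ with a pseudometric $\dist$ and an action of $S_R$, such that the following hold.
\begin{itemize}
\item If $\varphi$ is satisfiable, there is a map $p$ from $X$ to probability distributions on $[R]$ with $p(\sigma x)=\sigma p(x)$ and $\|p(x)-p(x')\|_1\le\dist(x,x')$. With probability at least $1-\delta$, $p(x)$ is a point mass.
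\item If $\varphi$ is unsatisfiable, every $1$-Lipschitz $f:X\to\RR$ satisfies $\E_{x\sim\mu,\,\sigma\in S_R}|f(x)-f(\sigma x)|\le\delta$.
\end{itemize}
\end{lem}
\begin{proof}
Let $L=\lceil CR^2/\delta\rceil^8$ for a large constant $C$, apply Theorem~\ref{thm:lc}, and put $m=2L^3$.

\emph{Construction.} There are $m$ \emph{positions}. For each pair $s<t$ of positions, draw an independent uniform constraint $e_{st}$, called a \emph{seed}. Give its left endpoint to $s$ and its right endpoint to $t$. An \emph{answer} of a position is a tuple of $m-1$ labels, one for each endpoint it received. To the answers $a$ of each position, assign unit vectors $\chi_a\in\{\pm1/\sqrt d\}^d$ whose pairwise inner products are at most $1/(2L^2)$ in absolute value. Here $d=L^{O(1)}$, and the vectors do not depend on the seeds.

Each position also draws $Y_t=(b_t,\xi_t)$ independently, where $b_t$ is a uniform bit and the \emph{table} $\xi_t=(\xi_{t,r})_{r\in[R]}$ is uniform in $([-1,1]^d)^R$. Let $P=\{t:b_t=1\}$. The \emph{type} of the outcome consists of $P$, the endpoints received by the positions in $P$, and the seeds $e_{st}$ with both $s,t\in P$. A \emph{point} $x$ is a type together with the tables $(\xi_t)_{t\in P}$. The group $S_R$ acts on the index $r$.

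Call answers $a=(a_t)_{t\in P}$ \emph{consistent} if they satisfy $e_{st}$ for all $s<t$ in $P$. Let $\psi$ be clipping to $[-1,1]$. For points $x,x'$ of the same type, define
\[
G_r(x;a)=\sum_{t\in P}\psi(\langle\chi_{a_t},\xi_{t,r}\rangle),\qquad
\Delta(x,x')=\max_{r,\ a\text{ consistent}}|G_r(x;a)-G_r(x';a)|.
\]
Divide $[-1,1]$ into $md$ equal intervals. Let $\hat x$ be $x$ with each table entry rounded to the midpoint of its interval, so that $\Delta(x,\hat x)\le1$. Let $X$ be the set of rounded points, and let $\mu$ be the distribution of $\hat x$.

Join two points of $X$ of the same type by an edge of length $\Delta$. Join each point, by an edge of length $1$, to every point obtained by deleting one position from $P$. Let $\dist_0$ be the shortest path distance, and put $\dist=(4R/D)\dist_0$, where $D=\lceil\sqrt mL^{-1/8}\rceil$. All of this can be computed by enumeration in time $N^{L^{O(1)}}$.

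\emph{Satisfiable case.} Take all answers from one satisfying labeling, and write $G_r(x)$ for the resulting sums. Each $G_r$ is $1$-Lipschitz for $\dist_0$. Let $p_r(x)$ be proportional to
\[
\max\{0,\ G_r(x)-\max_{r'}G_{r'}(x)+D\}.
\]
These $R$ numbers are $2$-Lipschitz for $\dist_0$ and their sum is at least $D$, so $p$ is $1$-Lipschitz for $\dist$. It commutes with $S_R$.

The distribution $p(\hat x)$ is a point mass unless two of the unrounded sums $G_r(x)$ are within $D+2$ of each other. Given the type, these sums are independent, and each has $|P|$ independent symmetric terms in $[-1,1]$. Each term has variance $\Omega(1)$, since $\langle\chi_a,\xi_{t,r}\rangle$ has second moment $\frac13$ and fourth moment at most $\frac13$. Also, $|P|\ge m/4$ except with probability $O(1/m)$. By the Berry--Esseen theorem, the failure probability is $O(R^2D/\sqrt m)=O(R^2L^{-1/8})\le\delta$.

\emph{Unsatisfiable case.} Let $f$ be $1$-Lipschitz for $\dist_0$. Extend it to unrounded points by $F(x)=\min_{x'}(f(x')+\Delta(x,x'))$, where $x'\in X$ ranges over the points of the same type as $x$. Then $F$ is $1$-Lipschitz for $\Delta$ within each type, and $|F(x)-f(\hat x)|\le1$. So deleting a position changes $F$ by at most $3$. We will show that
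\begin{equation}\label{eq:var}
V:=\E\Var(F\mid\text{seeds},P)=O(m/\sqrt L).
\end{equation}
The action of $S_R$ preserves the type and the distribution of the tables, so $\E|f(\hat x)-f(\sigma\hat x)|\le2+2\sqrt V$. After scaling by $4R/D$, \eqref{eq:var} bounds this by $O(RL^{-1/8})\le\delta$, as required.

Let $\nabla_tF$ be the gradient in $\xi_t$, which is zero if $t\notin P$. At almost every point, for all directions $(w_t)$,
\begin{equation}\label{eq:grad}
\sum_t\langle w_t,\nabla_tF\rangle\le\max_{r,\ a\text{ consistent}}\ \sum_{t\in P}|\langle\chi_{a_t},w_{t,r}\rangle|.
\end{equation}
In particular, $|\nabla_tF|\le1$. Fix a set $J$ of $h=L^2$ positions. For $t\in J$, let $\mathcal F_t$ consist of all seeds, $Y_t$, and $(Y_s)_{s\notin J}$. Put
\[
w_t=\E[\nabla_tF\mid\mathcal F_t],\qquad A=\frac1h\sum_{t\in J}\E|w_t|^2=\frac1h\,\E\sum_{t\in J}\langle w_t,\nabla_tF\rangle.
\]

We first show that $A=O(L^{-1/2})$. Let $M_{st}(w,w')$ be the maximum of $|\langle\chi_a,w_r\rangle\langle\chi_{a'},w'_r\rangle|$ over all $r$ and all answers $a$ of $s$ and $a'$ of $t$ that satisfy their common seed. By \eqref{eq:grad} and Jensen's inequality,
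\begin{equation}\label{eq:pairs}
A^2\le\frac1h+\frac1{h^2}\sum_{s\ne t\in J}\E M_{st}(w_s,w_t).
\end{equation}
For $s\in J\setminus\{t\}$, let $w_t^s=\E[\nabla_tF\mid\mathcal F_t,\ b_s=0]$. Then $w_t-w_t^s=\E[(2b_s-1)\nabla_tF\mid\mathcal F_t]$, so Bessel's inequality gives $\sum_s|w_t-w_t^s|^2\le1$. On the unit ball, $M_{st}$ is $1$-Lipschitz in each argument. Hence replacing $M_{st}(w_s,w_t)$ by $M_{st}(w_s^t,w_t^s)$ changes the right side of \eqref{eq:pairs} by at most $2/\sqrt h=2/L$.

Now fix everything except the seed shared by $s$ and $t$. A type with $s\notin P$ contains at most $t$'s endpoint of that seed. So $w_t^s$ is a function of this endpoint alone, and likewise $w_s^t$ is a function of the other endpoint. Given $w$ with $|w|\le1$, list the pairs $(a,r)$ with $|\langle\chi_a,w_r\rangle|\ge1/L$. If the list has $\ell$ members, adding the corresponding vectors with suitable signs gives $(\ell/L)^2\le\ell+\ell^2/(2L^2)$. Thus $\ell\le2L^2$.

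Choosing a random member of each nonempty list, and reading its label for this seed, gives a labeling of the Label Cover instance. So the two lists contain answers satisfying the seed with probability at most $4L^4\cdot L^{-5}$. When they do not, $M_{st}(w_s^t,w_t^s)\le1/L$. Therefore $\E M_{st}(w_s^t,w_t^s)\le5/L$, and $A^2\le8/L$.

It remains to deduce \eqref{eq:var}. The functions of $Y_t$ split orthogonally into the constants, the multiples of $2b_t-1$, and the functions with mean zero over $\xi_t$. For fixed seeds, this gives an orthogonal decomposition $F=\sum_{S'\subseteq S}F_{S,S'}$, where $S$ is the set of positions using the second or third subspace and $S'$ is the set using the third. Let $\nu_{S,S'}=\E F_{S,S'}^2$, averaged also over the seeds. Then
\[
V=\sum_{S'\ne\emptyset}\nu_{S,S'},\qquad\sum_{S,S'}|S|\,\nu_{S,S'}=\sum_t\E\Var_{Y_t}F\le9m.
\]
So the terms with $|S|>L$ contribute at most $9m/L$ to $V$. For $t\in J$, the Poincar\'e inequality gives
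\[
\sum_{S\cap J=\{t\},\ t\in S'}\nu_{S,S'}=\E\Var_{\xi_t}\bigl(\E[F\mid\mathcal F_t]\bigr)\le\E|w_t|^2.
\]
Sum over $t\in J$, and average over a uniform $J$ of size $h$. If $|S|\le L$ and $t\in S$, then $\Pr[S\cap J=\{t\}]\ge\frac hm(1-\frac{Lh}m)=\frac h{2m}$. So the terms with $|S|\le L$ contribute at most $2m\sqrt{8/L}$ to $V$. This proves \eqref{eq:var}.
\end{proof}

\subsection{General Reduction}

Let $\calT$ be a test with $R$ rows, let $H$ be an instance with $k$ pairs, and let $X$ be an $(R,\delta)$-selector for $\varphi$, where $1/\delta$ is an integer. Let $Z$ be the set of all ports of $\calT$ and their row permutations. The instance $\calT[H]$ has new terminals $s_j,t_j$, and a vertex $(z,x,\theta)$ for each $z\in Z$, $x\in X$ and $\theta\in\{\delta,2\delta,\dots,1\}$. It has the following arcs of weight $\infty$.
\begin{itemize}
\item $s_j\to(z,x,\theta)$ if column $j$ of $z$ is entirely positive, and $(z,x,\theta)\to t_j$ if it is entirely nonpositive.
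\item $(z,x,\theta)\to(z',x,\theta)$ if $z\le z'$.
\item $(z,x,\theta)\to(\sigma z,\sigma x,\theta)$ for every $\sigma\in S_R$.
\item $(z,x,\theta)\to(z,x',\theta')$ if $\theta'\le\theta-\dist(x,x')$.
\end{itemize}
For a cell $c$, give the triple $(c,x,\theta)$ the weight $\w(c)\mu(x)\delta$. For each triple, add a copy of $H$ with its arc weights multiplied by the weight of the triple. For every $j$, add arcs of weight $\infty$ from $(\In_j(c),x,\theta)$ to the $j$th source of the copy, and from its $j$th sink to $(\Out_j(c),x,\theta)$.

Let $H_0$ consist of one arc $(u,v)$ of weight $1$, and arcs $s_j\to u$ and $v\to t_j$ of weight $\infty$ for all $j$.

\subsection{Completeness}

\begin{lem}\label{lem:comp}
Suppose that $\varphi$ is satisfiable, and that $H=H_0$ or $\calT$ is leak-proof. Then
\[
\OPT(\calT[H])\le\bigl(\cost(\calT)+\delta\,\w(\calT)\bigr)\OPT(H).
\]
\end{lem}
\begin{proof}
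Select $(c,x,\theta)$ if some row in the support of $p(x)$ is not quiet in $c$. The selected triples have weight at most $\cost(\calT)+\delta\,\w(\calT)$. Remove an optimal multicut from each selected copy.

Fix a pair $i$, and let $g(z,x)=\sum_{r:\,z_{ri}>0}p_r(x)$. We claim that $\theta\le g(z,x)$ at every vertex $(z,x,\theta)$ reachable from $s_i$. This suffices, because $g=0$ at the in-neighbors of $t_i$.

The claim holds at the out-neighbors of $s_i$, where $g=1$. The last three kinds of arcs preserve it, by the monotonicity of $g$ in $z$ and the two properties of $p$. Consider a path that enters a copy at $\In_j(c)$ and leaves at $\Out_{j'}(c)$. If the copy is not selected, $g$ has the same value at both ports. If it is selected, then $H\ne H_0$ and $j\ne j'$. In that case $\In_j(c)\le\Out_{j'}(c)$, so $g$ does not decrease.
\end{proof}

\subsection{Soundness}

\begin{lem}\label{lem:sound}
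Suppose that $\varphi$ is unsatisfiable, and that an arc set $C$ of finite weight separates pair $j$ in $\calT[H]$. There are symmetric $j$-separators $U_j^{x,\theta}$ with the following property. Apart from triples $(c,x,\theta)$ of total weight at most $6\delta\,\w(\calT)$, whenever $U_j^{x,\theta}$ cuts $c$, the set $C$ separates pair $j$ in the copy of $H$ at $(c,x,\theta)$.
\end{lem}
\begin{proof}
Let $f(z,x)$ be the largest $\theta$ such that $(z,x,\theta)$ is reachable from $s_j$ after removing $C$, or $0$ if there is none. The reachable vertices $(z,x,\theta)$ are exactly those with $\theta\le f(z,x)$. The arcs of weight $\infty$ ensure that $f$ is monotone in $z$, that $f(\sigma z,\sigma x)=f(z,x)$, and that $f(z,x')\ge f(z,x)-\dist(x,x')-\delta$. They also ensure that $f=1$ when column $j$ is entirely positive and $f=0$ when it is entirely nonpositive.

Fix $z$. The $1$-Lipschitz function $x\mapsto\min_{x'}(f(z,x')+\dist(x,x'))$ lies between $f(z,\cdot)-\delta$ and $f(z,\cdot)$. So by Lemma~\ref{lem:sel}, the function
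\[
\bar f(z,x):=\E_\sigma f(\sigma z,x)=\E_\sigma f(z,\sigma^{-1}x)
\]
satisfies $\E_x|f(z,x)-\bar f(z,x)|\le2\delta$.

Let $U_j^{x,\theta}$ be the upward closure of $\{z\in Z:\bar f(z,x)\ge\theta\}$, together with all matrices whose $j$th column is entirely positive. It is a symmetric $j$-separator, and it contains $z\in Z$ exactly when $\bar f(z,x)\ge\theta$. For fixed $z$ and random $(x,\theta)$, this membership differs from the reachability of $(z,x,\theta)$ with probability at most $3\delta$. Discard the triples for which they differ at $\In_j(c)$ or at $\Out_j(c)$. In any other triple where $U_j^{x,\theta}$ cuts $c$, the $j$th source of the copy is reachable and its $j$th sink is not.
\end{proof}

\subsection{Final Results}

Given $\varphi$ of size $N$, let $n=2^{\lceil\log N\rceil^3}$ and $k=k(n)$. In both proofs, taking $c$ small makes the instance small enough that we can apply the transformations of Section~\ref{sec:prelim} and then pad to exactly $n$ vertices. An approximation algorithm would then decide $\varphi$ in time $2^{O(\log^3N)}$.

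\paragraph{Few Pairs.}
Use $\calT^{\sf grid}_{k,R}[H_0]$ with $\delta=R^{-2}$.
\begin{itemize}
\item Completeness: by Lemma~\ref{lem:comp}, the optimum is at most $1+1/R$.
\item Soundness: apply Lemma~\ref{lem:sound} to every pair, and Lemma~\ref{lem:grid} to every $(x,\theta)$. The optimum is at least $k-k^2/R-6k/R$.
\end{itemize}
The gap is at least $k-5k^2/R$. Take $R=\lceil10(\log n)^{3c}\rceil$. Then the gap is at least $k-\frac12(\log n)^{-c}$, and the size is $N^{R^{O(1)}}=n^{o(1)}$ for small $c$. This proves Theorem~\ref{thm:few}.

\paragraph{Many Pairs.}
Let $\calT=\calT^{\sf gauss}_{k,Q}$, where the constant $Q$ is so large that $\cost(\calT)+1\le Q^{\epsilon/2}$ for all $k$. Choose $\delta$, depending only on $Q$, with $6\delta\,\w(\calT)\le1$. Define $H_t=\calT[H_{t-1}]$.

\begin{lem}\label{lem:rec}
Suppose that $\varphi$ is unsatisfiable. For every arc set $C$ of $H_t$ and every $q\in[0,1]^k$ supported on pairs separated by $C$,
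\[
\w(C)\ge\sum_jq_j-Q^{-t}\sum_{j\ne j'}q_jq_{j'}.
\]
\end{lem}
\begin{proof}
We may assume that $\w(C)<\infty$ and $q\ne0$. For $t=0$ and $S=\sum_jq_j$, the right side is at most $2S-S^2\le1=\w(C)$.

Let $t\ge1$. For each separated pair $j$, let $\tilde A_j$ be the set of triples $(c,x,\theta)$ such that $c\in A_j(U_j^{x,\theta})$ and $C$ separates pair $j$ in the corresponding copy of $H_{t-1}$. By Lemmas~\ref{lem:gauss} and~\ref{lem:sound}, $\w(\tilde A_j)\ge1$, and $\w(\tilde A_j\cap\tilde A_{j'})\le1/Q$ for $j\ne j'$.

In each copy, apply the induction hypothesis to the vector whose $j$th entry is $q_j/\w(\tilde A_j)$ if the triple lies in $\tilde A_j$, and $0$ otherwise. Add these inequalities with the weights of the triples. The linear terms sum to $\sum_jq_j$, and each quadratic term acquires a factor of at most $1/Q$.
\end{proof}

Use $H_t$ with $t=\lceil\log_Q2k\rceil$.
\begin{itemize}
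\item Completeness: by Lemma~\ref{lem:comp}, the optimum is at most $Q^{\epsilon t/2}\le(2kQ)^{\epsilon/2}$.
\item Soundness: by Lemma~\ref{lem:rec} with $q=(1,\dots,1)$, the optimum is at least $k/2$.
\end{itemize}
The gap is at least $2k^{1-\epsilon}$ once $k$ exceeds a constant depending on $\epsilon$. Smaller values of $k$ are covered by Theorem~\ref{thm:few}. Each of the $t$ rounds multiplies the size by $N^{O_\epsilon(1)}k^{O_\epsilon(\log\log k)}$. So the logarithm of the final size is
\[
O_\epsilon(\log k\log N+\log^2k\log\log k)\le\bigl(O_\epsilon(c^2)+o(1)\bigr)\log n.
\]
Taking $c$ small proves Theorem~\ref{thm:many}.

\section{Approximation Algorithm}\label{sec:alg}

We prove Theorem~\ref{thm:alg}. Solve the standard LP, which minimizes $\sum_e\w(e)x_e$ over lengths $x\ge0$ with $\dist_x(s_j,t_j)\ge1$ for all $j$. Scale the weights so that the LP value is $1$. Let $\alpha_j(v)=\min\{1,\dist_x(s_j,v)\}$, and write $\|a\|=\frac1k\sum_j|a_j|$ for $a\in\RR^k$. Put
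\[
L=\lceil100\ln n\rceil,\qquad\eta=\frac1{60L},\qquad\gamma=\frac{\eta^2}{60}.
\]

\paragraph{Rounding.}
Choose a multiset $I$ of $O(\gamma^{-2}\log n)$ pairs such that for all $u,v$, the averages of $\alpha_i(v)$ and of $|\alpha_i(u)-\alpha_i(v)|$ over $I$ are within $\gamma$ of their averages over $[k]$. Hoeffding's inequality and the method of conditional expectations provide such an $I$.

For $i\in I$, let $\hat\alpha_i(v)=\gamma\lfloor\alpha_i(v)/\gamma+\theta\rfloor$, where $\theta$ is uniform in $[0,1)$. Remove every arc with $x_e>\gamma$, and every arc along which some $\hat\alpha_i$ increases. The expected weight removed is at most $(|I|+1)/\gamma=O(\log^7n)$, and we can try all relevant $\theta$. In the remaining graph, remove a minimum $s_j$-$t_j$ cut for each $j$.

\paragraph{Analysis.}
We show that these $k$ minimum cuts have total weight at most $k(1-\eta^2/10)$. Let $b(v)$ be the average of $\hat\alpha_i(v)-\frac12$ over $i\in I$. Then $|b(v)|\le1$, and $b(v)$ is within $2\gamma$ of $\|\alpha(v)\|-\frac12$. No $\hat\alpha_i$ increases along a remaining arc. Hence, if $u$ reaches $v$ in the remaining graph, then $b(v)\le b(u)$ and
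\begin{equation}\label{eq:reach}
\|\alpha(u)-\alpha(v)\|\le b(u)-b(v)+3\gamma.
\end{equation}
Call $v$ \emph{central} if $|b(v)|\le\eta$. Let $\rho$ be the sum of $\w(e)x_e$ over the remaining arcs whose tail is not central. By max-flow min-cut, it suffices to find lengths for each pair $j$ that put $t_j$ at distance at least $1$ from $s_j$, with small total cost.

Suppose first that $\rho\ge\frac1{10}$. The potential $\phi_j=\alpha_j+\alpha_j(1-\alpha_j)b$ is $0$ at $s_j$ and $1$ at $t_j$, and it is nondecreasing in both $\alpha_j$ and $b$. Along a remaining arc $e=(u,v)$, it increases by at most the nonnegative quantity
\[
x_e\bigl(1+(1-2\alpha_j(u))b(u)+2\gamma\bigr),
\]
which we take as the length of $e$ for pair $j$. Its average over $j$ is at most $x_e(1-2b(u)^2+6\gamma)$. So the total cost is at most $k(1-\eta^2/5+6\gamma)=k(1-\eta^2/10)$.

Now suppose that $\rho<\frac1{10}$. Let $\pi_v$ be the distribution on vertices with $\pi_v(z)$ proportional to $e^{-L\|\alpha(v)-\alpha(z)\|}$, and let $\beta(v)=\E_{z\sim\pi_v}\alpha(z)$. The normalizing constant is at least $1$, so $L\E_{z\sim\pi_v}\|\alpha(v)-\alpha(z)\|$ is at most the entropy of $\pi_v$, which is at most $\ln n$. Also, $\pi_u\ge e^{-2L\|\alpha(u)-\alpha(v)\|}\pi_v$ pointwise. Therefore
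\[
\|\alpha(v)-\beta(v)\|\le\tfrac1{100},\qquad|\beta_j(u)-\beta_j(v)|\le2L\|\alpha(u)-\alpha(v)\|.
\]
Call $v$ \emph{$j$-good} if it is central and $|\alpha_j(v)-\beta_j(v)|\le\frac1{10}$. A central vertex is $j$-good for all but at most $k/10$ values of $j$.

Consider a remaining $s_j$-$t_j$ path. By \eqref{eq:reach}, $\beta_j$ varies by at most $6L\eta=\frac1{10}$ over its central vertices. So the values of $\alpha_j$ at its $j$-good vertices lie in an interval of length $\frac3{10}$. As $\alpha_j$ goes from $0$ to $1$, the arcs with a $j$-good tail cover at most $\frac3{10}+\gamma\le\frac12$ of $[0,1]$. The other arcs of the path therefore have total $x$-length at least $\frac12$. For pair $j$, give length $2x_e$ to each arc whose tail is not $j$-good, and length $0$ to the rest. The total cost is at most $2k(\rho+\frac1{10})\le\frac25k$.

In both cases, the output has weight at most $k(1-\eta^2/10)+O(\log^7n)$ times the LP value. This proves Theorem~\ref{thm:alg}.

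\begin{thebibliography}{ALMSS98}

\bibitem[AAC07]{AAC07}
A.~Agarwal, N.~Alon, and M.~Charikar. Improved approximation for directed cut problems. In \emph{STOC}, pages 671--680, 2007.

\bibitem[ALMSS98]{ALMSS98}
S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{Journal of the ACM}, 45(3):501--555, 1998.

\bibitem[AS98]{AS98}
S.~Arora and S.~Safra. Probabilistic checking of proofs: a new characterization of NP. \emph{Journal of the ACM}, 45(1):70--122, 1998.

\bibitem[BS26]{BS26}
G.~Bodwin and L.~Samborska. Improved upper bounds for the directed flow-cut gap. arXiv:2604.03412, 2026.

\bibitem[CK09]{CK09}
J.~Chuzhoy and S.~Khanna. Polynomial flow-cut gaps and hardness of directed cut problems. \emph{Journal of the ACM}, 56(2), 2009.

\bibitem[CL12]{CL12}
D.~Cordero-Erausquin and M.~Ledoux. Hypercontractive measures, Talagrand's inequality, and influences. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Mathematics 2050. Springer, 2012.

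\bibitem[CM17]{CM17}
C.~Chekuri and V.~Madan. Approximating multicut and the demand graph. In \emph{SODA}, 2017. arXiv:1607.07200.

\bibitem[EVW13]{EVW13}
A.~Ene, J.~Vondr\'ak, and Y.~Wu. Local distribution and the symmetry gap: approximability of multiway partitioning problems. In \emph{SODA}, pages 306--325, 2013.

\bibitem[Lee17]{Lee17}
E.~Lee. Improved hardness for cut, interdiction, and firefighter problems. In \emph{ICALP}, 2017. arXiv:1607.05133.

\bibitem[Ope26a]{OAI-VC}
OpenAI. The factor-two hardness threshold for Vertex Cover. Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem[Ope26b]{OAI-UG}
OpenAI. The Unique Games Theorem. Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem[Raz98]{Raz98}
R.~Raz. A parallel repetition theorem. \emph{SIAM Journal on Computing}, 27(3):763--803, 1998.

\bibitem[SSZ04]{SSZ04}
M.~Saks, A.~Samorodnitsky, and L.~Zosin. A lower bound on the integrality gap for minimum multicut in directed networks. \emph{Combinatorica}, 24(3):525--530, 2004.

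\end{thebibliography}

\end{document}
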